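\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amssymb,theorem}
\newenvironment{proof}{{\bf Proof}:}{\vskip 5mm }
\newenvironment{rem}{{\bf Remark}:}{\vskip 5mm }
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{{\cal O}}
\newcommand{\Spec}{\mathrm{Spec}\,}
\newcommand{\gr}{\mathrm{gr}\,}
\newcommand{\Li}{\mathrm{Li}}

\begin{document}
\title{On the integrality of instanton numbers for Calabi-Yau threefolds with any number of moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\begin{abstract}
We consider an algebraic family of Calabi-Yau threefolds, with any number of moduli, near a point of maximal degeneracy. We prove that its canonical coordinates and instanton numbers are integral at every prime where the family has smooth reduction near this point, including 2 and 3. With no hypothesis on the reduction, we prove that the instanton numbers become integers when summed over the degenerations with a given cubic form and a given direction in the monodromy cone.
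\end{abstract}

\begin{center}
{\large {\bf Introduction}}
\end{center}

At a point of maximal degeneracy, or {\it cusp}, a family of Calabi-Yau threefolds with $r$ moduli has canonical coordinates $q_1,\dots,q_r$. Its Yukawa couplings are the third logarithmic derivatives of
$$\frac16\,\kappa(\log q)+\sum_\beta n_\beta\, \Li_3(q^\beta),$$
where $\kappa$ is a cubic form. Mirror symmetry predicts that the $q_i$ have integral expansions and that the instanton numbers $n_\beta$ are integers ([COGP], [M1], [M2]). The first prediction is known for many hypergeometric and toric families ([LY], [KR], [GHHPS]). The second follows from [IP] when the family has a mirror for which the mirror theorem is proved. The problem is to deduce both from the family itself.

Stienstra [Sti] and Kontsevich, Schwarz and Vologodsky [KSV] proposed to use the crystalline Frobenius. In this way Vologodsky [V] obtained both statements over $\Z[N^{-1}]$ for one-parameter families with a semi-stable model over that ring (see also [SchV]). There $N$ is divisible by $6$, and a compatibility for motivic vanishing cycles is assumed. Beukers and Vlasenko [BV] gave an elementary treatment of some explicit families at almost all primes. Bai, Lee and Pomerleano [BLP] went in the opposite direction, from integrality to a Frobenius structure. The crystalline method needs a good integral model, and it loses the small primes.

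We prove three results, valid for any $r$. Theorem \ref{th1} establishes both predictions for a family that is smooth over $\Z[N^{-1}]$ near the cusp. Here $N$ is arbitrary, and no model over the boundary is required. Theorem \ref{th2} has no arithmetic hypothesis: the instanton numbers, summed over the finitely many cusps of the same type, are integers. Theorem \ref{th3} removes the sum outside a set of primes that is read off from the periods. At the remaining primes we do not prove integrality for an individual cusp.

We work with the \'etale local system instead of the crystal. The proof has two parts.

The first part is local. The canonical coordinates, and the exponentials of the second derivatives of the prepotential, are Kummer classes. This is the point of view of [D] and [V]. The rest of the local system lifts the latter classes to a class with coefficients in a symmetric square. We show that the existence of such a lift over the open unit polydisk forces the $n_\beta$ to be $p$-adic integers, for every $p$.

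The second part is global. At a bad prime the Kummer classes are at first defined only close to the cusp. We continue them along the strata of an arithmetic model and obtain a finite cover of a whole unit polydisk. A generic direction in the monodromy cone selects a curve in the special fiber along which to continue. The monodromy keeps its shape along this curve, because the algebra it generates is its own commutant. This step resembles the use of tame symbols for the A-polynomial in [CL]. The curve has only finitely many components because the monodromy pairing of [StV] is a polynomial whose coefficients are sums of mixed volumes.

Section 1 states the results. Section 2 collects the facts from Hodge theory, including an unconditional form of the limit 1-motive of [V]. Section 3 contains the local part. In Section 4 we compare the complex and the $p$-adic functions and deduce the theorems from the existence of the finite cover. The cover is constructed in Section 5.

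\section{Terminology and statements of the results}

{\bf 1.1. Cusps.} Let $S$ be a smooth quasi-projective $\Q$-scheme of pure dimension $r\geq 1$. Let $\pi:X\to S$ be a smooth projective family of connected threefolds with
$$h^{1,0}=h^{2,0}=0,\qquad h^{3,0}=1,\qquad h^{2,1}=r.$$
The scheme $S$ need not be geometrically connected, so families over number fields are included. Let $V$ be $R^3\pi_*\Z$ modulo torsion, with its unimodular symplectic form, and let $V_\ell$ be the corresponding $\Z_\ell$-sheaf. Fix a smooth projective compactification $\overline S$ whose boundary has strict normal crossings.

Let $a\in\overline S(\C)$ lie on $r$ boundary components. Let $N_1,\dots,N_r$ be the logarithms of the unipotent parts of the local monodromies, and let $W_\cdot\subset V$ be the saturated weight filtration of $\sum N_j$, centered at $3$. Following [M2], we call $a$ a {\it cusp} if $W_0=W_1$ has rank $1$, $W_2$ has rank $r+1$, and the $N_j$ induce a basis of $L_a\otimes\Q$, where
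$$L_a=Hom(Gr^W_2,Gr^W_0).$$
The local monodromies are then $\pm\exp N_j$ (see 2.1), so $N_j\in L_a$. Let $\sigma_a$ be the cone spanned by the $N_j$, and let $k_a$ be the index of $\sum\Z N_j$ in $L_a$. The cusp is {\it small} if $k_a=1$.

Each $u\in L_a\otimes\Q$ comes from a unique linear combination $N_u$ of the $N_j$. For a generator $e$ of $Gr_6^W$ put
$$\kappa_a(u,u',u'')=\langle e,N_uN_{u'}N_{u''}e\rangle,\qquad \kappa_a(u)=\kappa_a(u,u,u).$$
We fix the sign of the symplectic form so that $\kappa_a$ is positive inside $\sigma_a$. By the Hodge-Riemann relations this sign does not depend on $a$.

{\bf 1.2. Canonical coordinates and instanton numbers.} Let $M_a$ be the dual of $L_a$. Near $a$ the filtration $W_\cdot$ makes $V$ a variation of mixed Hodge-Tate structures, and an extension of $\Z(-1)$ by $\Z$ is an invertible function ([D]). Thus the extensions $W_2$ and $W_4/W_0$ give invertible functions
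$$q^\beta\quad(\beta\in M_a),\qquad f(u,u')\quad(u,u'\in L_a)$$
on a punctured neighborhood of $a$. They are multiplicative in each argument. Their orders along the $j$-th boundary component are $\beta(N_j)$ and $\kappa_a(N_j,u,u')$. The $q^\beta$ are Morrison's canonical coordinates. Define vector fields by $\delta_uq^\beta=\beta(u)q^\beta$. The normalized Yukawa coupling is $\delta_{u''}\log f(u,u')$. There is a unique holomorphic germ $\Psi_a$, vanishing at $a$, such that
\begin{equation}\label{prep}
f(u,u')=\mathrm{const}\cdot q^{\kappa_a(u,u',\cdot)}\exp(\delta_u\delta_{u'}\Psi_a)
\end{equation}
(see 2.2). At a small cusp, the basis dual to the $N_j$ gives local coordinates $q_1,\dots,q_r$. The {\it instanton numbers} are defined by
$$\Psi_a=\sum_{\beta\ne0}n_\beta(a)\,\Li_3(q^\beta),\qquad \Li_3(x)=\sum_{k\geq1}x^k/k^3.$$

{\bf 1.3. Sheets.} Let $(L,\kappa)$ be the lattice and the cubic form of some cusp, and let $M$ be the dual lattice. Choose a vector $v$ in the cone of this cusp that lies on no rational hyperplane. We call $(L,\kappa,v)$ a {\it type}, and keep it fixed throughout the paper.

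At a cusp $a$ the map $q$ has degree $k_a$. Its inverse therefore has $k_a$ branches, which are series in fractional powers of $q$. A {\it sheet} consists of

i) a cusp $a$,

ii) an isomorphism $(L_a,\kappa_a)\simeq(L,\kappa)$ under which $\sigma_a$ contains $v$,

iii) a branch of the inverse of $q$ at $a$.

\noindent Let $\Omega$ be the algebraically closed field of Hahn series $\sum c_\beta q^\beta$, with $c_\beta\in\C$ and with $\beta\in M\otimes\Q$ ordered by $\beta(v)$. The {\it leading coefficient} of a series is the coefficient of its least exponent. A sheet $b$ is an $\Omega$-point of $S$, and it gives series $\Psi_b$ and $f_b(u,u')$ in $\Omega$. The sum of the $\Psi_b$ over the branches at one cusp has exponents in $M$.

{\bf 1.4. Statement of main results.}

\begin{theorem}\label{th1}
Let $a\in\overline S(\Q)$ be a small cusp and let $N\geq1$. Assume that a neighborhood of $a$ is the generic fiber of a smooth $\Z[N^{-1}]$-scheme, and that $a$ extends to a section. Assume that the boundary components through $a$ have equations $t_1,\dots,t_r$ which are \'etale coordinates along this section. If $X$ extends to a smooth proper scheme over the locus $t_1\cdots t_r\neq0$, then
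$$q_j\in t_j\cdot\Z[N^{-1}][[t_1,\dots,t_r]]^*,\qquad n_\beta(a)\in\Z[N^{-1}].$$
\end{theorem}

\begin{theorem}\label{th2}
For any family as in 1.1 and any type, the set of sheets is finite, and
$$\sum_b\Psi_b=\sum_{\beta\in M,\ \beta(v)>0}n_\beta\,\Li_3(q^\beta)\qquad\text{with }\ n_\beta\in\Z.$$
In particular, if a small cusp gives the only sheet of its type, then its instanton numbers are integers.
\end{theorem}

\begin{theorem}\label{th3}
Let $a$ be a small cusp which is defined over $\Q$, together with each boundary component through it. Regard $a$ as a sheet of type $(L_a,\kappa_a,v)$. Let $p$ be a prime and $u\in L_a$. Assume that for every other sheet $b$ the series $f_a(u,u)-f_b(u,u)$ is nonzero, and that its leading coefficient is a unit at all places above $p$. Then all $n_\beta(a)$ are $p$-integral.
\end{theorem}

Theorems \ref{th2} and \ref{th3} also hold on coarse moduli spaces; see the remark at the end of 5.5.

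\section{Hodge Theory}

{\bf 2.1. The standard module.} Let $H=\Z e_0\oplus M\oplus L\oplus\Z e$, graded in degrees $0,1,2,3$. Give it the symplectic form with $\langle e,e_0\rangle=1$ and $\langle u,\beta\rangle=-\beta(u)$. Define commuting operators on $H\otimes\Q$ by
$$N_ue=u,\qquad N_uu'=\kappa(u,u',\cdot),\qquad N_u\beta=\beta(u)e_0,\qquad N_ue_0=0.$$
Since $V$ has rank $2r+2$, at a cusp $Gr_3^W=0$, and the limit Hodge structure is of Hodge-Tate type. If $(L_a,\kappa_a)=(L,\kappa)$, duality identifies $Gr^WV$ with $H$.

The limit Hodge structure is polarized by $N_v$. So $\kappa(v)>0$, and $\kappa(v,u,u)$ is negative definite on the hyperplane $\kappa(v,v,u)=0$. Consequently $N_v:L\otimes\R\to M\otimes\R$ is bijective, and
\begin{equation}\label{hess}
\|u\|^2:=-(\partial_u^2\log\kappa)(v)
\end{equation}
is a positive definite quadratic form.

\begin{lemma}\label{lin}
Extend scalars to any field of characteristic $0$.

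a) An endomorphism of $H$ of degree $0$ that commutes with all $N_u$ is a scalar. It is $\pm1$ if it is symplectic.

b) An endomorphism of degree $-1$ that commutes with all $N_u$ is one of the $N_u$.

c) Let a filtered space have associated graded $H$. Let some operators lower the filtration, with graded parts spanning all the $N_u$. Then the steps of the filtration are the sums of the images of the $i$-fold products of these operators. They are also the common kernels of such products.
\end{lemma}
\begin{proof}
The vector $e$ generates $H$ under the $N_u$. So a commuting endomorphism is determined by its value on $e$, which gives a) and b). The same fact gives the first statement of c). By duality no nonzero element of degree $i$ is killed by all $i$-fold products, which gives the second.
\end{proof}
Part a) shows that the local monodromies at a cusp are $\pm\exp N_j$.

{\bf 2.2. The connection near a cusp.} The Hodge filtration ${\cal F}^\cdot$ is opposite to $W_\cdot$ in the limit, and hence near $a$. So the de Rham bundle is $\bigoplus_i{\cal F}^i\cap W_{2i}$. In flat bases of the graded pieces, the connection matrix has degree $-1$, by Griffiths transversality. With the usual powers of $2\pi i$ absorbed in the bases, its entries are the forms $d\log q^\beta$ and $d\log f(u,u')$ ([D]). Its residues are the operators $N_j$ on $H$.

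Flatness says that $\delta_{u''}\log f(u,u')$ is symmetric in $u,u',u''$. If $c_\beta(u,u')q^\beta$ is a nonconstant term of $\log(f/q^\kappa)$, then $\beta\otimes c_\beta$ is a symmetric tensor. Hence $c_\beta$ is a multiple of $\beta\otimes\beta$. This proves (\ref{prep}).

{\bf 2.3. The limit 1-motive.} From now on we fix a prime $p$ and an isomorphism $\C\simeq\overline\Q_p$. The definitions of 1.1 and 1.2 then apply to families over a finite extension $K$ of $\Q_p$.

Let $a$ be a cusp of such a family, with local equations $t_j$ for the boundary. Restrict the family to the curve $t_1=\dots=t_r=s^2$. The limit $V_{lim}$ with respect to $s$ is a mixed Hodge structure, and $V_{lim}\otimes\hat\Z$ is a Galois module.

\begin{lemma}\label{const}
After a finite extension of $K$, the leading coefficients in $s$ of $q^\beta$ and $f(u,u')$ lie in $K^*$. Their Kummer classes are the extension classes of $W_2$ and $W_4/W_0$ in the Galois module $V_{lim}\otimes\hat\Z$.
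\end{lemma}
\begin{proof}
As in [V], it suffices to realize these two extensions by 1-motives. We use Deligne's conjecture, proved in [BRS] (see [BK] for the compatibility of the realizations). It says that for a variety $Y$ over $K$, the largest Hodge substructure of 1-motive type in $H^n(Y,\Q(1))$ is the realization of a 1-motive over $K$, compatibly with the Galois actions.

Let ${\cal E}$ be the elliptic curve $y^2+xy=x^3-s$. Its Tate parameter is $s+O(s^2)$. So $H^1_{lim}({\cal E})=\Q\oplus\Q(-1)$ in all realizations, and the monodromy is nontrivial. The monodromy invariants in $W_2(V_{lim}\otimes H^1_{lim}({\cal E}))$ therefore project isomorphically onto $W_2V_{lim}\otimes\Q$.

Let $Y$ be the special fiber of a regular projective model of the fiber product of $X$ and ${\cal E}$. By the local invariant cycle theorem, $W_2V_{lim}\otimes\Q$ is a quotient of $W_2H^4(Y,\Q)$, compatibly with the Hodge structures and the Galois actions. Since $Gr_2^WH^4(Y)$ is polarizable, the part of 1-motive type already surjects onto it. A quotient Hodge structure corresponds to a quotient 1-motive, defined over a finite extension of $K$. A Galois stable lattice corresponds to an isogenous 1-motive. So $W_2V_{lim}(1)$ is the realization of a 1-motive $[\Z^r\to\mathbb{G}_m]$.

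Finally, $(N_1,\dots,N_r)$ embeds $(W_4/W_0)(1)$ rationally in $W_2^{\oplus r}$, in all realizations. So this extension also comes from a 1-motive.
\end{proof}

\section{p-adic Hodge Theory}

{\bf 3.1. Tate flags.} A {\it chart} consists of the following data:

i) a regular domain $R$, obtained by completing a flat $\Z_p$-algebra of finite type along a closed point or a smooth connected curve of the special fiber, called the {\it center};

ii) a strict normal crossings divisor $D=\bigcup_{j=1}^kD_j$ on $\Spec R$ containing the special fiber, with $D_j=\{z_j=0\}$;

iii) a morphism $Y=\Spec R-D\to S$.

\noindent The closed points of $Y$ are spectra of finite extensions of $\Q_p$.

Consider a self-dual filtration $W_0\subset W_2\subset W_4\subset W_6=V_\ell$ on $Y$ whose graded pieces are free of ranks $1,r,r,1$. Put $\gr V_\ell=\bigoplus_i Gr^W_{2i}(i)$. We call the filtration a {\it Tate flag} if $\pi_1(Y)$ acts on $\gr V_\ell$ through $\pm1$. For $\ell=p$ we call it an {\it ordinary flag} if a quadratic twist of $\gr V_p$ extends to a lisse sheaf on $\Spec R$. A flag of either kind is unique.

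\begin{lemma}\label{ord}
If $V_\ell$ has a Tate flag for one prime $\ell\neq p$, then $V_p$ has an ordinary flag.
\end{lemma}
\begin{proof}
Twist both sheaves by the quadratic character that acts on $\gr V_\ell$. Let $x$ be a closed point of $Y$. By [O], the alternating trace of an element of the Weil group on the cohomology of $X_x$ is the same in $\ell$-adic cohomology and in $D_{pst}$ of $p$-adic cohomology. We have $H^1=H^5=0$, while $H^2$ is spanned by divisors and $H^4$ is dual to $H^2$. So the traces on $H^3$ agree. Hence $V_p|_x$ is semi-stable, with slopes $0,1,2,3$ of multiplicities $1,r,r,1$.

These multiplicities are the Hodge numbers. By weak admissibility, the part of slope $\leq i$ is an admissible subobject. Thus $V_p|_x$ has a self-dual filtration whose graded pieces are unramified twists of $\Q_p(-i)$ (cf.\ [PR]). Its Hodge-Tate filtration is this filtration tensored with $\C_p$.

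To put these filtrations into a family we use the Hodge-Tate period map, as in [S2]. Let $U$ be a connected affinoid in the rigid generic fiber of $Y$, and let $\tilde U$ be a connected component of the tower of frames of $V_p$ over $U$. The relative Hodge-Tate filtration ([S1], 7.9 and 8.8) defines a continuous map from the Berkovich space of $\tilde U$ to that of a flag variety. The points above classical points are dense, and they map to $\Q_p$-points. The set of $\Q_p$-points is compact and totally disconnected. So the map is constant, and we get a flag of local systems on $U$.

These flags glue by uniqueness. They descend to $Y$, because a connected finite \'etale cover of $Y$ has a connected rigid generic fiber (apply [dJ1], 7.3.5, to the normalization of $R$). The sheaf $\gr V_p$ is unramified at every closed point of $Y$. By [KS], Proposition 4.1, it extends to $\Spec R$.
\end{proof}

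{\bf 3.2. Markings and Kummer functions.} Suppose that $V_\ell$ has a flag of either kind. The extensions between adjacent graded pieces are Kummer classes. Their valuations along $D_j$ form a section $N_j$ over $D_j$ of the sheaf of endomorphisms of $\gr V_\ell$ of degree $-1$. If $\ell\ne p$, or if $D_j$ is horizontal, $N_j$ is the graded part of the logarithm of the monodromy around $D_j$.

Assume that $R$ is local, and put $N(w)=\sum w_jN_j$. If the $z_j$ have valuations $w_j$ at a closed point $x\in Y$, then $N(w)$ is the graded part of the monodromy operator of $V_\ell|_x$. For $\ell=p$ this refers to $D_{st}$.

The $N_j$ commute with each other. Indeed, pass to the strict henselization and reduce modulo $\ell^n$. The Kummer classes are then monomials in the $z_j$ times units. The matrix cup product of two consecutive extension classes vanishes. By the Merkurjev-Suslin theorem it vanishes in $K_2/\ell^n$ of the fraction field. The iterated tame symbol along $D_i$ and $D_j$ takes this relation to $[N_i,N_j]=0$.

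Let $\varepsilon_j$ be the standard basis of $\Z^k$. A {\it marking} of a local chart is a homomorphism $\nu:\Z^k\to L$ with finite cokernel that has the following property. For every prime $\ell$, including $p$, the sheaf $V_\ell$ has a Tate flag, and there is a graded symplectic isomorphism
\begin{equation}\label{mark}
\gr V_\ell\simeq H\otimes\Z_\ell\qquad\text{taking }N_j\text{ to }N_{\nu(\varepsilon_j)}
\end{equation}
on a geometric stalk. By Lemma \ref{lin} this isomorphism is unique up to sign.

Given a marking, $W_2$ and $W_4/W_0$ define classes in
\begin{equation}\label{kum}
H^1(Y,\hat\Z(1))=R^*\times\prod_jz_j^{\hat\Z}.
\end{equation}
Their exponents $\beta(\nu\varepsilon_j)$ and $\kappa(\nu\varepsilon_j,u,u')$ lie in $\Q\cap\hat\Z=\Z$. So these classes are well defined invertible functions on $Y$. We denote them by $q^\beta$ and $f(u,u')$, and call them the {\it Kummer functions}.

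\begin{lemma}\label{spread}
Let the center of a chart lie in $D_1\cap\dots\cap D_r$, and let $V_\ell$ be tame along $D$ for all $\ell\neq p$. Let $\nu:\Z^r\to L$ be injective. Assume one of the following.

a) The completion of the chart at some point of the center has a marking that restricts to $\nu$.

b) The chart is local, $D_1\cap\dots\cap D_r$ is the closure of a cusp $a$, and $N_j\mapsto\nu(\varepsilon_j)$ defines an isomorphism $(L_a,\kappa_a)\simeq(L,\kappa)$.

\noindent Then for every $\ell$, including $p$, the sheaf $V_\ell$ has a Tate flag on $Y$, and (\ref{mark}) holds for $j\leq r$.
\end{lemma}
\begin{proof}
Let $\ell\neq p$. The ring $R$ is complete along its center. So, by Abhyankar's lemma, the inertia group of $D_1\cap\dots\cap D_r$ is normal in the tame fundamental group of $Y$, which acts on it by the cyclotomic character. By Lemma \ref{lin} c) the given flag on the stalk is stable under $\pi_1(Y)$. By Lemma \ref{lin} a) the action on $\gr V_\ell$ is by $\pm1$.

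Lemma \ref{ord} now gives an ordinary flag on $V_p$. In case a) it extends the given flag, by uniqueness. In case b) the monodromy logarithms lower it, so it equals $W_\cdot$ by Lemma \ref{lin} c) and a count of ranks. The operators $N_1,\dots,N_r$ are sections over the whole center. So Lemma \ref{lin} a) applies again.
\end{proof}

{\bf 3.3. The divisibility theorem in one variable.} Let $T=\Spec\Z_p[[s]][1/ps]$, and let
$$0\to\Z_p\to\mathbb{L}\to\Z_p(-1)\to0$$
be the Kummer sheaf of $s$. Let $\mathbb{S}$ be the sheaf of symmetric tensors in $(\mathbb{L}\otimes\mathbb{L})(3)$. Its graded pieces are $\Z_p(3)$, $\Z_p(2)$ and the quotient $\Z_p(1)$. Every unit on $T$ can be written uniquely as
$$f=c\,s^n\prod_{d\geq1}(1-s^d)^{a_d},\qquad c\in\Q_p^*,\quad n\in\Z,\quad a_d\in\Z_p.$$

\begin{proposition}\label{one}
If the Kummer class of $f$ lifts to $H^1(T,\mathbb{S})$, then $a_d\in d^2\Z_p$ for all $d$.
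\end{proposition}
\begin{proof}
Fix $j$ prime to $p$, and define $m_i\in\Q_p$ by
$$p^{3i}m_i=\sum_{d\mid j}dp^i\,a_{dp^i}.$$
Thus $m_i=\sum_{d\mid j}d^3\,a_{dp^i}/(dp^i)^2$. By M\"obius inversion in $j$, it suffices to show that all $m_i$ lie in $\Z_p$. We assume this for $i<k$ and prove it for $i=k$.

{\it Step 1. Witt vectors.} Let $T_n$ be the cover of $T$ obtained by adjoining $\zeta_{p^n}$ and $x=s^{1/p^n}$. It has trivial Picard group, and $\mathbb{S}/p^n$ is constant on it. So the lift restricts to a triple $(h_n,g_n,f)$ of units modulo $p^n$-th powers. We discard constants and powers of $x$, and write the group $1+x\Z_p[\zeta_{p^n}][[x]]$ additively.

The restricted class is invariant under the Galois group of $T_n/T$. The automorphism $\rho:x\mapsto\zeta_{p^n}x$ acts on the coordinates of $\mathbb{S}$ by $(h,g,f)\mapsto(h+2g+f,g+f,f)$. Let $\tau\in Gal(\overline\Q_p/\Q_p)$ act fixing $x$, and let $\chi$ be the cyclotomic character. Invariance gives
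\begin{equation}\label{inv}
(\rho-1)^2h_n=2f,\qquad \tau h_n=\chi(\tau)^{-2}h_n\pmod{p^n}.
\end{equation}
We also have $h_{n+1}=h_n$ modulo $p^n$.

Send a series in $x$ to the $p$-typical Witt vector whose $i$-th ghost component is the coefficient of $x^{jp^i}$ in $-x\frac{d}{dx}\log$ of the series. Then $\rho$ becomes multiplication by $[\zeta_{p^n}^j]$, and the passage from $n$ to $n+1$ becomes the Verschiebung. At level $n=0$ the ghost components of $f$ are
$$c_i=\sum_{l\leq i}p^{3l}m_l.$$

{\it Step 2. Passage to the limit.} Let $A=W(\cO_{\C_p}^\flat)$, with its Frobenius $\phi$ and Fontaine's map $\theta$. Let $\epsilon$ be the Teichm\"uller lift of $(\zeta_{p^n}^j)_n$. For $i\in\Z$ put
$$\epsilon_i=\phi^{-i}\epsilon,\qquad\mu_i=\epsilon_i-1,\qquad \xi_i=\mu_i/\mu_{i+1}.$$
Write $\mu=\mu_0$, $\lambda=\mu_{k+2}$ and $\eta_n=\mu_{-n}/\lambda$. The map $A\to W_{n+k+2}(\cO_{\C_p})$ with ghost components $\theta\phi^{i-n}$ is surjective, with kernel $(\eta_n)$ ([BMS], Section 3). It takes $\epsilon$ to $[\zeta^j_{p^n}]$. One checks on ghost components that the Verschiebung corresponds to multiplication by $\eta_{n+1}/\eta_n$.

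Lift $h_n$ to $\tilde h_n\in A$, and lift the level $0$ vector of $f$ to $\tilde f\in A$. By (\ref{inv}),
$$\mu^2\tilde h_n\equiv2\tilde f\,\eta_n/\eta_0\pmod{(p^n,\eta_n)}.$$
Multiply by $\mu=\lambda\eta_0$. We obtain $y_n\in A$ with
$$\mu^3\tilde h_n\equiv\eta_ny_n\pmod{p^n},\qquad y_n\equiv2\lambda\tilde f\pmod{\mu}.$$
Since $\eta_n$ is not a zero divisor modulo $p^n$, the class of $y_n$ modulo $(p^n,\mu^3)$ is independent of the lift $\tilde h_n$. These classes are compatible as $n$ varies.

The ring $\overline A=A/(\xi_0\cdots\xi_k)^3$ is a quotient of $A/\mu^3$. It is $p$-adically complete and has no $p$-torsion. So the $y_n$ have a limit $y\in\overline A$. In $\overline A$ we have $\mu_{-n}\to0$, and hence $\tau\mu_{-n}/\mu_{-n}\to\chi(\tau)$. The second relation in (\ref{inv}) now gives
\begin{equation}\label{gal}
\tau y=\chi(\tau)^{-3}\,(\tau\mu/\mu)^3\,(\tau\lambda/\lambda)\,y.
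\end{equation}

{\it Step 3. Computation of $y$.} We have $\overline A[1/p]=\prod_{i=0}^kA[1/p]/\xi_i^3$. The map $\phi^i$ identifies the $i$-th factor with $B_{dR}^+/Fil^3$, whose Galois invariants are $\Q_p$, by Tate's theorem. In each factor $\lambda$ is invertible and $\mu$ is nilpotent. Put
$$\gamma=\frac1{2\lambda}\left(\frac{\log(1+\mu)}{\mu}\right)^3\in\overline A[1/p]^*.$$
By (\ref{gal}) the element $\gamma y$ is invariant. Its image under $\theta\phi^i$ is $\theta\phi^i(\tilde f)=c_i$. Therefore $\gamma y=(c_0,\dots,c_k)$.

For $0\leq l\leq k$ put
$$b_l=\lambda\,\epsilon_l(\epsilon_l+1)\,(\xi_0\cdots\xi_{l-1})^3\in\overline A.$$
This element vanishes in the factors $i<l$. In the factors $i\geq l$ we can write $\epsilon_l=e^t$ and $\epsilon=e^{p^lt}$, with $t^3=0$. There
$$\gamma b_l=p^{3l}\,\frac{t^3e^t(e^t+1)}{2(e^t-1)^3}=p^{3l},$$
because the power series in the middle is $1+O(t^4)$. It follows that $y=\sum_{l\leq k}m_lb_l$. By the induction hypothesis, $m_kb_k\in\overline A$.

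It remains to check that $b_k$ is nonzero in $\overline A/p=\cO_{\C_p}^\flat/(\xi_0\cdots\xi_k)^3$. Normalize the valuation of $\mu_k$ to be $1$. Then $\lambda(\epsilon_k+1)$ has valuation $p^{-2}$ for odd $p$, and $5/4$ for $p=2$. In both cases this is less than $3(1-1/p)$, the valuation of $\xi_k^3$. Hence $m_k\in\Z_p$.
\end{proof}

{\bf 3.4. Several variables.} Choose a basis of $M$ and let $q_1,\dots,q_r$ be the corresponding monomials. Put
$$B=\Z_p[[q_1,\dots,q_r]],\qquad F=\mathrm{Frac}\,B,\qquad T=\Spec B[1/pq_1\cdots q_r].$$
Let $0\to\Z_p\to\mathbb{L}\to M\otimes\Z_p(-1)\to0$ be the Kummer sheaf of the $q^\beta$, and define $\mathbb{S}$ as before. Its top quotient is the module of symmetric bilinear forms on $L$ with values in $\Z_p(1)$.

Suppose that over some $T$-scheme the sheaf $V_p$ has a Tate flag, with $\gr V_p\simeq H\otimes\Z_p$ up to sign and $W_2\otimes W_0=\mathbb{L}$. Then $\mathbb{L}$ is Lagrangian in $V_p\otimes W_0$, and its Lagrangian complements form a torsor under $\mathbb{S}$. The class of this torsor lifts the extension class of $W_4/W_0$. We call it the {\it Lagrangian class}.

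\begin{proposition}\label{many}
Let $f(u,u')\in\cO(T)^*$ be symmetric and multiplicative in each argument. Assume that, up to a constant and a monomial,
$$f(u,u')=\exp\Bigl(\delta_u\delta_{u'}\sum n_\beta\,\Li_3(q^\beta)\Bigr),$$
where $q^\beta$ runs over the nonconstant monomials of $B$. If the Kummer class of $f$ lifts to $H^1(F,\mathbb{S})$, then all $n_\beta$ lie in $\Z_p$.
\end{proposition}
\begin{proof}
Let $x\in T$ have codimension one. The residue of the lift at $x$ lies in $H^0(k(x),\mathbb{S}(-1))$. It vanishes in the top quotient, since $f$ is a unit. The remaining graded pieces are sums of $\Z_p(1)$ and $\Z_p(2)$, which have no invariants over $k(x)$. So the residue is zero. By purity of the branch locus the lift extends to $T$.

Let $u\in L$ have positive coordinates. Restrict along $q^\beta\mapsto s^{\beta(u)}$. The restriction of $\mathbb{L}$ maps to the Kummer sheaf of $s$, by the identity on $\Z_p$ and by $u$ on $M$. So Proposition \ref{one} applies to the restriction of $f(u,u)$. Up to a constant and a power of $s$, this restriction is
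$$\prod_\beta(1-s^{\beta(u)})^{-\beta(u)^2n_\beta}.$$
Hence $\sum_{\beta(u)=d}n_\beta\in\Z_p$ for every $d$. Given $\beta_0$, take $u_i=m+c^i$, where $c$ exceeds the degree of $q^{\beta_0}$ and $m$ is large. Then $\beta_0$ is the only exponent with $\beta(u)=\beta_0(u)$.
\end{proof}

\section{Comparison}

{\bf 4.1. Plan of the proofs.} The theorems follow from Proposition \ref{many} and the next two propositions. The first is proved in 4.2, and the second in Section 5.

\begin{proposition}\label{comp}
In the situation of Lemma \ref{spread} b), suppose that $\nu$ extends to a marking. Then the expansions at $a$ of the Kummer functions coincide with those of the functions $q^\beta$ and $f(u,u')$ of 1.2.
\end{proposition}

\begin{proposition}\label{cover}
There is a basis of $M$, positive on $v$, with the following property. There exist a finite \'etale $F$-algebra $E$ and elements $f(u,u')\in E^*$, symmetric and multiplicative in each argument, such that:

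a) the Kummer class of $f$ lifts to $H^1(E,\mathbb{S})$;

b) if $m\kappa(u,u',\cdot)\in M$, then $f(u,u')^m/q^{m\kappa(u,u',\cdot)}$ and its inverse are integral over $B$;

c) the $F$-homomorphisms $E\to\Omega$ correspond bijectively to the sheets, and the one corresponding to $b$ takes $f$ to $f_b$.
\end{proposition}

We shall use the following remark. Suppose that a complex number lies in $\Z_p$ for all $p\nmid N$ and all isomorphisms $\C\simeq\overline\Q_p$. Then it is algebraic, and almost all primes split completely in the field it generates. So it lies in $\Z[N^{-1}]$.

{\bf Proof of Theorem \ref{th1}.} Let $p\nmid N$. Consider the chart $R=\Z_p[[t_1,\dots,t_r]]$ with $D=\{pt_1\cdots t_r=0\}$. For $\ell\neq p$ the sheaf $V_\ell$ is unramified along $p=0$. It is tame along the other components, since they are horizontal. Lemma \ref{spread} b) gives Tate flags for all primes, and hence classes $q^\beta$ and $f(u,u')$ in the group (\ref{kum}).

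By Lemma \ref{const}, the exponent of $p$ in each of these classes is a rational number. It vanishes in $\Z_\ell$ for $\ell\ne p$, so it is zero. Thus we have a marking that sends the component $p=0$ to $0\in L$. The Kummer functions satisfy $q_j\in t_jR^*$, so $R=B$. By Proposition \ref{comp} they are the functions of 1.2. Proposition \ref{many}, applied to the Lagrangian class, gives $n_\beta(a)\in\Z_p$. The remark finishes the proof.

{\bf Proof of Theorem \ref{th2}.} The set of sheets is finite by Proposition \ref{cover} c). The corestriction of the lift in a) is a class in $H^1(F,\mathbb{S})$ that lifts the Kummer class of the norm $\mathrm{Nm}_{E/F}f$. By b) this norm lies in $\cO(T)^*$. By c) and (\ref{prep}) it equals
$$\exp\Bigl(\delta_u\delta_{u'}\sum_b\Psi_b\Bigr)$$
up to a constant and a monomial. So $n_\beta\in\Z_p$ by Proposition \ref{many}. This holds for every $p$ and every isomorphism $\C\simeq\overline\Q_p$. Hence $n_\beta\in\Z$.

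{\bf Proof of Theorem \ref{th3}.} By Theorem \ref{th1} and its proof, with a sufficiently divisible $N$, the series $\Psi_a$ and $f_a$ have rational coefficients. Let $E'$ be the field factor of $E$ to which the sheet $a$ belongs. Since $a$ is small, $\kappa$ is integral. So $g=f(u,u)/q^{\kappa(u,u,\cdot)}\in E'$ is integral over $B$, and
$$P(x)=\prod_b(x-g_b)\in B[x],$$
where $b$ runs over the sheets belonging to $E'$.

Suppose that $g_a$ has a coefficient outside $\Z_p$. Let $cq^\beta$ be the first such term, and let $g_0$ be the sum of the earlier terms. The leading coefficient of $P(g_0+q^\beta x)$ lies in $\Z_p[x]$. Each factor $g_0+q^\beta x-g_b$ contributes to it either a monic linear polynomial or the leading coefficient of $g_a-g_b$, which is a unit. The factor with $b=a$ contributes $x-c$. So $c$ is integral, a contradiction.

Thus $g_a\in B$. It follows that $g=g_a$ in $E'$, and so $g_b=g_a$ for every sheet $b$ of $E'$. By hypothesis this forces $b=a$. Hence $E'=F$, and Proposition \ref{many} applies to $f_a$.

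{\bf 4.2. Proof of Proposition \ref{comp}.} Both sets of functions are compatible with base change, so we may assume that the monodromy is unipotent. We work on a small punctured $p$-adic polydisk around $a$, after a finite extension of the constants.

The functor $D_{dR}$ is exact on de Rham local systems, and these are stable under subquotients. It takes $V_p$ to the Gauss-Manin connection with its Hodge filtration ([S1], [LZ]). It takes the Kummer sheaf of a unit $x$ to the filtered extension with connection form $d\log x$. So the Tate flag gives a horizontal flag that is opposite to ${\cal F}^\cdot$ and has trivial graded connections.

On a small polydisk the connection has the constant form $d+\sum N_j\,dt_j/t_j$. By Lemma \ref{lin} c), it has only one horizontal flag with trivial graded pieces of ranks $1,r,r,1$. So our flag has the same expansion at $a$ as the complex flag.

We now have two flat bases of the graded bundle, one from 2.2 and one from (\ref{mark}). In each basis the entries of the connection matrix are the corresponding forms $d\log q^\beta$ and $d\log f(u,u')$, and the residues are the $N_{\nu(\varepsilon_j)}$. By Lemma \ref{lin} a) the two bases differ by a scalar. So the logarithmic derivatives agree.

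The leading coefficients agree by Lemma \ref{const}, since $K^*$ embeds in $H^1(K,\hat\Z(1))$ for every finite extension $K$ of $\Q_p$.

\section{Continuation from the cusps}

This section proves Proposition \ref{cover}. The construction is carried out on all connected components of $S_{\Q_p}$ at once. To simplify the notation we write as if there were only one.

{\bf 5.1. An arithmetic model.} We choose the following data.

i) A regular projective flat $\Z_p$-scheme ${\cal S}$ with an action of a finite group $G$, and a morphism ${\cal S}_{\Q_p}\to\overline S_{\Q_p}$ that is generically Galois with group $G$.

ii) A $G$-stable strict normal crossings divisor $D\subset{\cal S}$ that contains the special fiber and the preimage of the boundary.

iii) A projective, log smooth, saturated morphism ${\cal X}\to({\cal S},D)$. The log structure of ${\cal X}$ is Zariski, and is trivial over ${\cal S}-D$.

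iv) A morphism $\varphi$ from ${\cal X}|_{{\cal S}-D}$ to the pullback of $X$ that is an alteration on each component of each fiber.

Such data exist. By [IT], Theorem 3.5, a projective model of $X\to S$ becomes log smooth after alterations of the source and the target. It becomes saturated after a log blow-up of the base and the extraction of roots ([Ka]; see also [ALT]). These properties survive a further alteration of the base. By [dJ2], Theorem 5.13, we can choose that alteration to satisfy i) and ii).

For $\ell\neq p$ the sheaf $V_\ell$ is tame along $D$. Indeed, it is tame on every curve by [N], and [KS], Proposition 4.2, applies. Each closed point $y\in{\cal S}$ gives a local chart $\hat\cO_y$, and we speak of markings of $y$.

{\bf 5.2. The monodromy pairing.} We recall a consequence of the weight spectral sequence. Take a projective strictly semi-stable scheme of relative dimension $3$ over a ring of $p$-adic integers, and let $\Delta$ be its geometric dual complex. For every $\ell$ the natural map $\iota$ from $H^3(\Delta,\Q_\ell)$ to $H^3$ of the geometric generic fiber is injective. The cube of the monodromy operator is
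\begin{equation}\label{cube}
\pm\,\iota\circ b\circ\iota^t.
\end{equation}
Here $\iota^t$ is the transpose of $\iota$ under Poincar\'e duality, and $b:H_3(\Delta)\to H^3(\Delta)$ is the form for which the $3$-simplices are orthonormal. For $\ell\neq p$ see [RZ] and [StV]. For $\ell=p$ the formula is read in $D_{st}$, and comes from the spectral sequence of [Mo] and [Nk] through the comparison theorem [T]. See [BGV] for a uniform treatment of the two spectral sequences.

\begin{lemma}\label{vol}
Let $y$ be a closed point at which $V_\ell$ has a Tate flag for every $\ell$. There is a nonzero cubic form $P_y(w)$ with non-negative rational coefficients that has the following property. For every $\ell$ and every generator $e$ of $Gr_6^WV_\ell(3)$,
$$\langle e,N(w)^3e\rangle=c_\ell\,P_y(w)\qquad\text{for some }c_\ell\in\Q_\ell^*.$$
\end{lemma}
\begin{proof}
We may make an unramified extension of the chart. The strata of the fiber ${\cal X}_{\bar y}$ index a complex of cones over $\R_{\geq0}^k$. Let $\Delta_w$ be the fiber of this complex over an interior point $w$.

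By iii), every edge of every cone maps onto a coordinate axis. So each cell $z$ of $\Delta_w$ is a Minkowski sum $\sum_jw_j\Delta_{z,j}$ of fixed rational polytopes, and the combinatorial type $\Delta$ of $\Delta_w$ does not depend on $w$. The normalized volume $\mathrm{vol}_z(w)$ of a $3$-cell is a cubic form. Its coefficients are positive multiples of mixed volumes, so they are rational and non-negative.

We have $H^3(\Delta,\Z)=H^3_{Zar}({\cal X}_{\bar y},\Z)$. Proper base change therefore gives a morphism of local systems on $Y$,
$$\iota:H^3(\Delta,\Q_\ell)\to{\cal H}_\ell,$$
where the source is constant and ${\cal H}_\ell$ is the third direct image from ${\cal X}$.

Let $x\in Y$ be a closed point with valuation vector $w$. After a ramified base change, the model ${\cal X}_x$ has a strictly semi-stable toroidal resolution ([KKMS]). Its dual complex is a unimodular triangulation of a dilate of $\Delta_w$. So the cube of the monodromy operator at $x$ is given by (\ref{cube}), with $b$ replaced by the positive definite form
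$$b_w(c,c)=\sum_zc_z^2\,\mathrm{vol}_z(w).$$

The image of $\varphi_*\iota$ consists of invariant vectors, so it lies in $W_0$. Hence $c=\iota^t\varphi^*e$ is a well defined vector of $H_3(\Delta,\Q_\ell)$, independent of $x$. We obtain
\begin{equation}\label{pair}
\deg\varphi\cdot\langle e,N(w)^3e\rangle=\pm\,b_w(c,c).
\end{equation}
This is an identity of cubic forms, since every vector $(1,w_2,\dots,w_k)$ of positive integers occurs as a valuation vector.

It remains to show that $c$ is a nonzero multiple of a rational vector that is independent of $\ell$. Fix one point $x$. For $\ell\neq p$, the cohomology $H^3(|X^{an}_{\bar x}|,\Q_\ell)$ of the Berkovich space is the space of vectors with open stabilizer in $V_\ell\otimes\Q$ ([Be]). Here that space is the line $W_0$. So $H^3(|X^{an}_{\bar x}|,\Q)$ is a line. Let $c_0\in H^3(\Delta,\Q)$ be the pullback of a generator. It is nonzero, because $\varphi^*$ is injective.

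For every $\ell$, including $p$, the vector $\iota(c_0)$ is nonzero, invariant, and lies in the image of $\varphi^*$. So it spans $\varphi^*W_0$. It follows that $c$ pairs nontrivially with $c_0$. By (\ref{cube}) it also follows that $b_wc$ is a multiple of $c_0$. Thus $c$ is a nonzero multiple of the rational vector $b_w^{-1}c_0$. The lemma follows from (\ref{pair}).
\end{proof}

{\bf 5.3. Continuation along a stratum.} Let $C$ be a connected component of the intersection of $r$ components $D_1,\dots,D_r$ of $D$. Either $C$ is a smooth projective curve over a finite field, and we call it {\it vertical}, or it is the spectrum of a ring of $p$-adic integers, and we call it {\it horizontal}.

\begin{lemma}\label{cont}
Let $\nu:\Z^r\to L$ be injective. If $C$ is vertical, assume that $\nu$ extends to a marking at one point of $C$. If $C$ is horizontal, assume condition b) of Lemma \ref{spread}. Then $\nu$ extends uniquely to a marking at every closed point of $C$. The Kummer functions at these points come from functions on the formal neighborhood of $C$, with zeros and poles only along $D$.
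\end{lemma}
\begin{proof}
Cover $C$ by small charts. By Lemma \ref{spread} all $V_\ell$ have Tate flags on them, and (\ref{mark}) holds for $j\leq r$. Let $y\in C$ lie on one more component $D_{r+1}$. The operator $N_{r+1}$ commutes with $N_1,\dots,N_r$. By Lemma \ref{lin} b) it equals $N_{u_\ell}$, where $u_\ell=N_{r+1}e\in L\otimes\Z_\ell$. Lemma \ref{vol} gives
$$\kappa(\nu w+su_\ell)=c_\ell\,P_y(w,s),\qquad w\in\Z^r.$$
Setting $s=0$ shows that $c_\ell$ is rational and independent of $\ell$. Differentiating in $s$ shows the same for $\kappa(\nu w,\nu w,u_\ell)$. The functionals $\kappa(u,u,\cdot)$ span $M\otimes\Q$. So $u_\ell$ is a rational vector independent of $\ell$. It is integral at every prime, so it lies in $L$. This gives the unique extension of $\nu$.

Now let $C$ be vertical, and let $R$ be a chart along an affine part of $C$, with ideal $I$. The Picard group of $R$ is that of an affine curve over a finite field, so it is finite. Hence
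$$H^1(Y,\hat\Z(1))=\varprojlim\cO(Y)^*/n.$$
The group $1+I$ is $p$-adically complete. The quotient $\Gamma=\cO(Y)^*/(1+I)$ is finitely generated. An element of $\Gamma$ is determined, up to a finite group, by its orders along $D_1,\dots,D_r$ and by the divisor of its leading coefficient on the complete curve $C$. So a class comes from a function exactly when these orders and this divisor, which a priori have coefficients in $\hat\Z$, have coefficients in $\Z$. For our classes this can be checked at each point of $C$, where it follows from the existence of the marking. The functions are unique, so they glue.
\end{proof}

We also need a converse for horizontal $C$. Let $\nu$ be a marking of its closed point, with $v\in\nu(\R^r_{\geq0})$, and let $a'$ be a geometric generic point of $C$. For $u$ near $v$ the operator $N_u$ satisfies hard Lefschetz on $H$. So the Tate flag is the monodromy weight filtration, and $a'$ is a cusp. The map $N_j\mapsto\nu(\varepsilon_j)$ identifies $L_{a'}\otimes\Z_\ell$ with $L\otimes\Z_\ell$ for all $\ell$, so it identifies $L_{a'}$ with $L$. The two cubic forms differ by a rational factor that is positive and is a unit at every prime. Hence they are equal.

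{\bf 5.4. Finiteness.} Let $\Sigma=\R_{\geq0}^{r+1}$. Let ${\cal I}$ be the set of pairs $(y,\nu)$, where $y$ lies on $r+1$ components of $D$ and $\nu$ is a marking of $y$ with $v\in\nu(\Sigma)$. The automorphism group of $(L,\kappa)$ may be infinite, and then a point with one marking has infinitely many.

\begin{lemma}\label{fin}
The set ${\cal I}$ is finite.
\end{lemma}
\begin{proof}
There are finitely many points $y$, so we fix one. By Lemma \ref{vol} the form $Q=\kappa\circ\nu$ is a rational multiple of $P_y$. The multiple is positive, because $\kappa(v)>0$. For two markings, the forms $Q$ differ by a factor that is a unit at every prime. So $Q$ does not depend on $\nu$, and its coefficients are non-negative.

Write $v=\nu(w)$ with $w\in\Sigma$. Then $Q(w)=\kappa(v)$, and (\ref{hess}) gives
\begin{equation}\label{bound}
\|\nu\varepsilon_j\|^2=-\partial_j^2\log Q(w)\leq\left(\frac{\partial_jQ(w)}{\kappa(v)}\right)^2.
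\end{equation}
Euler's identity gives $w_j\,\partial_jQ(w)\leq3\kappa(v)$, so $w_j\|\nu\varepsilon_j\|\leq3$. The norm has a positive minimum on $L-\{0\}$. So the $w_j$ with $\nu\varepsilon_j\neq0$ are bounded independently of $\nu$. The form $Q$ does not involve the other variables. Hence the right side of (\ref{bound}) is bounded, and each $\nu\varepsilon_j$ lies in a fixed finite set.
\end{proof}

{\bf 5.5. Proof of Proposition \ref{cover}.}

{\it Step 1. A formal scheme.} Let $(y,\nu)\in{\cal I}$. The set $\nu^{-1}(v)\cap\Sigma$ is a segment or a half-line. Since $v$ lies on no rational hyperplane, each endpoint is interior to a facet on which $\nu$ is injective. Call these one or two facets {\it good}. The image of any other proper face misses $v$.

By Lemma \ref{fin} there is a cone $\sigma$, spanned by a basis of $L$ and containing $v$, that meets the images of all these other faces only at $0$. We use the dual basis of $M$ to define $B$.

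Remove from ${\cal S}$ the closed strata of $D$ that do not contain $y$. Over the remaining open set, take the affine toroidal modification ${\cal T}_{y,\nu}$ defined by the subcone $\Sigma\cap\nu^{-1}(\sigma)$. On it the monomial divisors $\sum_j\beta_i(\nu\varepsilon_j)D_j$ are effective, where $\beta_1,\dots,\beta_r$ is the basis of $M$. Their intersection is the union of the strata whose cones have image meeting the interior of $\sigma$. These strata are $y$ and the one-dimensional strata of the good facets. They are not changed by the modification.

Complete ${\cal T}_{y,\nu}$ along the part of this intersection that lies in the special fiber. This part consists of $y$ and at most two open vertical curves. Glue two such completions along a common curve whenever the markings agree on the corresponding facet. Call the result $\mathfrak{Z}$.

By Lemma \ref{cont}, a marked curve has exactly one marking at each point where it meets a further component of $D$. So each open curve is completed to a projective curve, with each missing point added once. By Lemma \ref{fin}, the reduced scheme of $\mathfrak{Z}$ is proper over $\mathbb{F}_p$, of dimension at most one.

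The completion of ${\cal S}$ along two curves meeting at $y$ is the fiber product of the completions along each curve over $\hat\cO_y$. So the functions of Lemma \ref{cont} patch together. The functions $q_1,\dots,q_r$ are regular on $\mathfrak{Z}$, and $(p,q_1,\dots,q_r)$ is an ideal of definition. Thus $\mathfrak{Z}$ is proper over $\mathrm{Spf}\,B$. The group $G$ acts on it over $B$, by transport of structure.

{\it Step 2. Algebraization.} The closed fiber has dimension at most one. So it has an ample line bundle, and this bundle lifts to $\mathfrak{Z}$. By [EGA], 5.4.5 and 5.4.1, $\mathfrak{Z}$ is the completion of a projective $B$-scheme $Z$ with an action of $G$ and a morphism $Z\to{\cal S}$. The completed local rings of $Z$ at closed points are those of the ${\cal T}_{y,\nu}$. So $Z$ is normal of dimension $r+1$, and its generic points map to the generic point of ${\cal S}$.

Let $o\in\Spec B$ be the prime $(q_1,\dots,q_r)$. The points of $Z$ over $o$ are the generic points of the horizontal strata of good facets. There are finitely many of them, and each has codimension $r$ in $Z$. So a component of $Z$ containing such a point is dominant and generically finite over $B$. Discard the other components. Let $\tilde E$ be the ring of rational functions on what remains, and put $E=\tilde E^G$. This is a finite \'etale $F$-algebra, and $\Spec E$ maps to $S$.

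For large $n$ the function $(q_1\cdots q_r)^nf(u,u')$ is regular on $\mathfrak{Z}$ and $G$-invariant. By the theorem on formal functions, $f(u,u')\in E$. The function $f(u,u')^m/q^{m\kappa(u,u',\cdot)}$ has order zero along every $D_j$. So it is a unit of the finite $B$-algebra $H^0(Z,\cO)$. This proves b).

{\it Step 3. The Lagrangian class.} Let $Z^\circ$ be the preimage of ${\cal S}-D$. Consider the finite \'etale cover of $Z^\circ$ that classifies the following structures on $V_p/p^n$: a flag; an isomorphism of its twisted graded module with $H/p^n$, up to sign; and isomorphisms of the two extensions $W_2$ and $W_4/W_0$, twisted by $W_0$, with the Kummer extensions of $q$ and $f$.

Over each chart there is a canonical $p$-adic structure of this kind. Indeed, the isomorphisms of extensions are unique, because $\Z_p(1)$ has no nonzero sections. By normality, the resulting sections extend to the normalization of $Z$ in the cover. They patch to a section over $\mathfrak{Z}$, and this section algebraizes.

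So the structure exists over $\tilde E$, compatibly for all $n$. Being canonical, it is $G$-invariant and descends to $E$. The Lagrangian class of 3.4 proves a).

{\it Step 4. The sheets.} An $F$-homomorphism $E\to\Omega$ is a $G$-orbit of $\Omega$-points of $Z$ over $B\subset\Omega$. The valuation of $\Omega$ has center $o$ on $B$. By properness, such a point specializes to a point over $o$. By the end of 5.3, this gives a cusp $a'$ of ${\cal S}$ with an isomorphism $(L_{a'},\kappa_{a'})\simeq(L,\kappa)$ and with $v\in\sigma_{a'}$. By Proposition \ref{comp}, the $\Omega$-point is a branch of the inverse of $q$ at $a'$.

Let $a\in\overline S(\C)$ be the image of $a'$. The monodromy logarithms at $a'$ are non-negative combinations of those at $a$, and they are linearly independent. So $a$ is a cusp, $L_a=L_{a'}$ and $\sigma_{a'}\subset\sigma_a$. Thus the image of our $\Omega$-point in $S$ is a sheet $b$. By Proposition \ref{comp} again, $f$ goes to $f_b$.

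Conversely, a sheet is an $\Omega$-point of $S$ at which the local equations $t_1,\dots,t_r$ have $\Q$-linearly independent valuations. So it lies over a generic point, and its lifts to ${\cal S}$ form one $G$-orbit. On ${\cal S}$ the $t_j$ are monomials in the equations of $D$ times units. So the center $a'$ of a lift lies on $r$ components of $D$. It is therefore a cusp, with $L_{a'}=L_a$ and $v\in\sigma_{a'}$. Lemma \ref{cont}, applied to the closure of $a'$, gives an element $(y,\nu)\in{\cal I}$. Since $v\in\sigma$, the lift has a center on ${\cal T}_{y,\nu}$, and so defines an $\Omega$-point of $Z$. This point lies over $B\subset\Omega$ by Proposition \ref{comp}.

The two constructions are inverse to each other. This proves c), and completes the proofs of Proposition \ref{cover} and of the theorems.

\vskip 3mm
\begin{rem}
Suppose that a finite group $\Pi$ acts generically freely on $S$, and that each of its elements lifts to an automorphism of $X$. This is how a coarse moduli space is presented. Then $\Pi$ permutes the sheets freely, and Theorems \ref{th2} and \ref{th3} hold with one sheet from each orbit. Indeed, over a component with a cusp, two lifts of the same element differ on $V$ by an automorphism of finite order, which is $\pm1$ by Lemma \ref{lin}. The Kummer functions and the Lagrangian class are not affected by this sign. So in 5.1 one can take ${\cal S}$ to be Galois over $S/\Pi$, and the proof is unchanged.
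\end{rem}

\begin{center}
{\bf REFERENCES}
\end{center}

[ALT] K. Adiprasito, G. Liu, M. Temkin, {\it Semistable reduction in characteristic 0}, arXiv:1810.03131.

[Be] V. Berkovich, {\it An analog of Tate's conjecture over local and finitely generated fields}, Int. Math. Res. Not. (2000), no. 13.

[BGV] F. Binda, M. Gallauer, A. Vezzani, {\it Motivic monodromy and p-adic cohomology theories}, arXiv:2306.05099.

[BK] L. Barbieri-Viale, B. Kahn, {\it On the derived category of 1-motives}, Ast\'erisque 381 (2016).

[BLP] S. Bai, J. H. Lee, D. Pomerleano, {\it Arithmetic geometry of quantum connections on Calabi-Yau 3-folds}, arXiv:2601.01654.

[BMS] B. Bhatt, M. Morrow, P. Scholze, {\it Integral p-adic Hodge theory}, Publ. Math. IHES 128 (2018).

[BRS] L. Barbieri-Viale, A. Rosenschon, M. Saito, {\it Deligne's conjecture on 1-motives}, Ann. of Math. 158 (2003).

[BV] F. Beukers, M. Vlasenko, {\it On p-integrality of instanton numbers}, Pure Appl. Math. Q. 19 (2023).

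[CL] D. Cooper, D. Long, {\it The A-polynomial has ones in the corners}, Bull. London Math. Soc. 29 (1997).

[COGP] P. Candelas, X. de la Ossa, P. Green, L. Parkes, {\it A pair of Calabi-Yau manifolds as an exactly soluble superconformal theory}, Nuclear Phys. B 359 (1991).

[D] P. Deligne, {\it Local behavior of Hodge structures at infinity}, Mirror Symmetry II, AMS/IP Stud. Adv. Math. 1 (1997).

[dJ1] A. J. de Jong, {\it Crystalline Dieudonn\'e module theory via formal and rigid geometry}, Publ. Math. IHES 82 (1995).

[dJ2] A. J. de Jong, {\it Families of curves and alterations}, Ann. Inst. Fourier 47 (1997).

[EGA] A. Grothendieck, {\it \'El\'ements de g\'eom\'etrie alg\'ebrique III, premi\`ere partie}, Publ. Math. IHES 11 (1961).

[GHHPS] S. Ganatra, A. Hanlon, J. Hicks, D. Pomerleano, N. Sheridan, {\it Integrality of mirror maps and arithmetic homological mirror symmetry for Greene-Plesser mirrors}, preprint (2023).

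[IP] E. Ionel, T. Parker, {\it The Gopakumar-Vafa formula for symplectic manifolds}, Ann. of Math. 187 (2018).

[IT] L. Illusie, M. Temkin, {\it Gabber's modification theorem (log smooth case)}, Expos\'e X, Ast\'erisque 363--364 (2014).

[Ka] F. Kato, {\it Integral morphisms and log blow-ups}, arXiv:2101.09104.

[KKMS] G. Kempf, F. Knudsen, D. Mumford, B. Saint-Donat, {\it Toroidal embeddings I}, LNM 339.

[KR] C. Krattenthaler, T. Rivoal, {\it On the integrality of the Taylor coefficients of mirror maps}, Duke Math. J. 151 (2010).

[KS] M. Kerz, A. Schmidt, {\it On different notions of tameness in arithmetic geometry}, Math. Ann. 346 (2010).

[KSV] M. Kontsevich, A. Schwarz, V. Vologodsky, {\it Integrality of instanton numbers and p-adic B-model}, Phys. Lett. B 637 (2006).

[LY] B. Lian, S.-T. Yau, {\it Mirror maps, modular relations and hypergeometric series I}, arXiv:hep-th/9507151.

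[LZ] R. Liu, X. Zhu, {\it Rigidity and a Riemann-Hilbert correspondence for p-adic local systems}, Invent. Math. 207 (2017).

[M1] D. Morrison, {\it Mirror symmetry and rational curves on quintic threefolds: a guide for mathematicians}, J. Amer. Math. Soc. 6 (1993).

[M2] D. Morrison, {\it Compactifications of moduli spaces inspired by mirror symmetry}, Ast\'erisque 218 (1993).

[Mo] A. Mokrane, {\it La suite spectrale des poids en cohomologie de Hyodo-Kato}, Duke Math. J. 72 (1993).

[N] C. Nakayama, {\it Nearby cycles for log smooth families}, Compositio Math. 112 (1998).

[Nk] Y. Nakkajima, {\it p-adic weight spectral sequences of log varieties}, J. Math. Sci. Univ. Tokyo 12 (2005).

[O] T. Ochiai, {\it l-independence of the trace of monodromy}, Math. Ann. 315 (1999).

[PR] B. Perrin-Riou, {\it Repr\'esentations p-adiques ordinaires}, Ast\'erisque 223 (1994).

[RZ] M. Rapoport, T. Zink, {\it \"Uber die lokale Zetafunktion von Shimuravariet\"aten}, Invent. Math. 68 (1982).

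[S1] P. Scholze, {\it p-adic Hodge theory for rigid-analytic varieties}, Forum Math. Pi 1 (2013).

[S2] P. Scholze, {\it On torsion in the cohomology of locally symmetric varieties}, Ann. of Math. 182 (2015).

[SchV] A. Schwarz, V. Vologodsky, {\it Integrality theorems in the theory of topological strings}, arXiv:0807.1714.

[Sti] J. Stienstra, {\it Ordinary Calabi-Yau-3 crystals}, Fields Inst. Commun. 38 (2003).

[StV] A. Stewart, V. Vologodsky, {\it Motivic integral of K3 surfaces over a non-archimedean field}, Adv. Math. 228 (2011).

[T] T. Tsuji, {\it p-adic \'etale cohomology and crystalline cohomology in the semi-stable reduction case}, Invent. Math. 137 (1999).

[V] V. Vologodsky, {\it On the N-integrality of instanton numbers}, arXiv:0707.4617.
\end{document}
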